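# Functoriality of Drinfeld's ℓ-independent fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drinfeld proved that the λ-adic pro-semisimple completion of the fundamental group of a smooth variety over $\mathbb F_p$ is independent of $\lambda\nmid p$. We prove that his isomorphisms are compatible with all morphisms of smooth varieties, as he conjectured. The proof supplements Frobenius traces with discriminants of quadratic forms, considered at all places simultaneously.

## 1. Introduction

Fix a prime $p$ and put $k=\overline{\mathbb F}_p$. A *place* always means a finite place not dividing $p$. Reductive groups need not be connected. We write $[G]$ for the GIT quotient of $G$ by $G^\circ$-conjugation.

### Known results

Let $X$ be a smooth connected variety over $\mathbb F_p$, with fundamental group $\Pi$. Extending Chin's theorem on identity components [C], Drinfeld proved that the λ-adic pro-semisimple completions of $\Pi$ all come from one group $\hat\Pi$ over $\overline{\mathbb Q}$, compatibly with Frobenius classes [D, Thm. 1.4.1].

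Later work treats crystalline monodromy groups and companions (D'Addezio [DA], Kedlaya [Ke]), smooth stacks (Shi [S]), and the excursion algebra (Gaitsgory–Lin–Reeves [GLR]).

To let $X$ vary, Drinfeld introduces the group
$$\hat\Pi^{\rm mot}=\hat\Pi\times_{\hat{\mathbb Z}}D,\qquad D=\operatorname{Hom}(\{p\text{-Weil numbers}\},\mathbb G_m).$$
Its representations over $\overline{\mathbb Q}_\lambda$ are the semisimple lisse sheaves whose Frobenius eigenvalues are Weil numbers. For a morphism $f:X'\to X$, pullback followed by semisimplification defines a homomorphism over $\overline{\mathbb Q}$,
$$\hat f_\lambda:\hat\Pi'^{\rm mot}\to\hat\Pi^{\rm mot},$$
up to conjugation by the identity component [D, §6.4].

Drinfeld conjectured that $\hat f_\lambda$ is independent of λ [D, Conj. 6.4.4]. He observed that this holds if the image of $\Pi'$ has finite index, or if $f$ is constant. He singled out a curve on a surface as an open case. To my knowledge the conjecture has remained open, even in that case.

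For general $f$, Frobenius traces show only that the induced map $[\hat\Pi'^{\rm mot}]\to[\hat\Pi^{\rm mot}]$ is independent of λ. This is weaker than conjugacy [Lar]. For example, the adjoint representation $SL_3\to SO_8$ and its conjugate by a reflection are conjugate element by element, but are not conjugate in $SO_8$.

### The new result

**Theorem A.** *Let $f:X'\to X$ be any morphism of smooth connected varieties over $\mathbb F_p$, with compatible base points. The $(\hat\Pi^{\rm mot})^\circ$-conjugacy class of $\hat f_\lambda$ is independent of the place $\lambda\nmid p$.*

Thus Drinfeld's isomorphisms form an isomorphism of functors. There is no restriction on the characteristic, dimension, ramification or monodromy, and no place prime to $p$ is excluded. We do not treat $\lambda\mid p$ or singular varieties.

Let $G$ be an algebraic group over $\overline{\mathbb Q}$. Following [D, §6.6], call $G$-local systems at different places *strongly compatible* if they come from one homomorphism $\hat\Pi^{\rm mot}\to G$. Composing that homomorphism with $\hat f_\lambda$ gives the following.

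**Corollary B.** *Semisimplified pullback preserves strong compatibility. In particular, the monodromy group of the semisimplified pullback, as a subgroup of $G$, is independent of λ up to $G^\circ$-conjugacy.*

### Method

The discriminants of an irreducible orthogonal compatible system of even rank come from one global square class (§3). We transfer this property to a twisted graph Laplacian attached to any configuration of subvarieties (§4). Varying the Laplacian turns these relations modulo squares into equalities (§5). These equalities determine $\hat f_\lambda$ (§6).

The passage to Laplacians is a version of Grothendieck's monodromy pairing. Proving irreducibility by second moments is Katz's method [Ka]. The final step is in the spirit of Gromov's reconstruction of metric measure spaces from random samples [G].

## 2. Tools

We use the following results of [D]. They are Theorem 1.4.1 and Propositions 3.3.4, 2.4.4, 2.3.1 and 2.3.3 there.

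**(D1)** The group $\hat\Pi\otimes\overline{\mathbb Q}_\lambda$ is the base change of the $\mathbb Q_\ell$-pro-semisimple completion of $\Pi$. For each power γ of a Frobenius element, its image $c(\gamma)\in[\hat\Pi]$ is a $\overline{\mathbb Q}$-point independent of λ. These points are Zariski dense. Moreover $\pi_0(\hat\Pi)=\Pi$, and $\hat\Pi^\circ$ is simply connected.

**(D2)** Let $G$ be pro-semisimple over an algebraically closed field of characteristic zero, with $G^\circ$ simply connected. An automorphism acting trivially on $[G]$ is conjugation by an element of $G^\circ$.

**(D3)** For $H$ pro-reductive, $\operatorname{Hom}(H,G)/G^\circ$ commutes with filtered projective limits in $G$ and with extensions of algebraically closed fields.

A *compatible system* on a smooth connected $k$-variety is a family of lisse $\overline{\mathbb Q}_\lambda$-sheaves on a model over a finite field, indexed by all places λ, with the same Frobenius characteristic polynomials. For a number field $E$, an *$E$-system* is the analogous family of $E_v$-sheaves, indexed by all places $v$ of $E$, with polynomials in $E[t]$.

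We enlarge the finite field freely. Sections and cohomology are geometric. From now on, *irreducible* for a sheaf means geometrically absolutely irreducible. We omit Tate twists in purely geometric calculations.

**(T1)** An arithmetically absolutely irreducible sheaf with finite-order determinant is pure of weight zero, has traces in a number field, and has companions at all places [La, De2, D′].

Consequently, suppose such sheaves are defined on dense open sets depending on $v$, and are compatible on overlaps. By Chebotarev they all extend to any one of these open sets. The same holds after a half-integral Tate twist. We use this without further comment.

**(T2)** A pure lisse sheaf $V$ on a smooth variety is geometrically semisimple [De1]. Separating the weights in its $L$-function determines the Frobenius polynomial on $H^0(V)$. On a curve it also determines the polynomial on $H^1(\bar C,j_*V)$. Hence these polynomials, and irreducibility, are independent of the place in a compatible system. So is $\chi_c$.

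**(T3)** Let $V$ be pure of weight $w$, with trace function $t$ on $\mathbb F_q$-points. By [De1], as the field grows,
$$\limsup\ q^{-w}\operatorname{avg}|t|^2=\dim\operatorname{End}(V).$$
If $V$ is irreducible, the expression is $1+O(q^{-1/2})$, with a constant depending only on the geometric sheaf. If $H^0(V)=0$, then $\operatorname{avg}t=O(q^{(w-1)/2})$.

**(T4)** A compact ℓ-adic Lie group has open Frattini subgroup. So, for a fixed lisse sheaf, a pullback has full monodromy as soon as one fixed finite étale cover stays connected. By Bertini [J, Thm. 6.3], this holds for general hyperplane sections in dimension at least two. It also holds for general high-degree hypersurface sections through finitely many prescribed points.

The *discriminant* of a nondegenerate symmetric form is its Gram determinant modulo squares. A family $(d_v)\in\prod_vE_v^\times/E_v^{\times2}$ is *global* if it is the image of one element of $E^\times$.

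A subset of $\mathbb Z^N$ is *dense* if it is dense in $\hat{\mathbb Z}^N$. Removing the zeros of a nonzero polynomial preserves density.

## 3. Global discriminants

**Lemma 1.** *Let $W$ be an irreducible $E$-system of even rank, with perfect symmetric pairings $W_v\otimes W_v\to E_v$. Then $(\operatorname{disc}W_v)_v$ is global.*

*Proof.* The determinant has order at most two. By (D1), the system comes from one irreducible orthogonal representation $V$ of $\hat\Pi$ over $\overline{\mathbb Q}$. Let $O$ be the two-element set of families of maximal isotropic subspaces of $V$.

For $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/E)$, consider pairs $(\alpha,u)$ such that:

- α is a σ-semilinear automorphism of $\hat\Pi$ fixing every $c(\gamma)$;
- $u$ is a σ-semilinear automorphism of $V$ with $u(gx)=\alpha(g)u(x)$.

The automorphism α exists by (D1) applied to λ and σλ; see [D, §1.4.2]. Then $u$ exists because the traces lie in $E$. By Schur's lemma, $u$ is a semilinear similitude.

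By (D2), $u$ is unique up to scalars and elements of $\hat\Pi^\circ$. Both act trivially on $O$. We therefore obtain a homomorphism
$$\varepsilon:\operatorname{Gal}(\overline{\mathbb Q}/E)\to\operatorname{Aut}(O)=\{\pm1\}.$$

We check that ε is continuous. Choose a finite-type quotient $M$ of $\hat\Pi$, with $M^\circ$ simply connected, through which $V$ factors. It has finitely many automorphisms modulo $M^\circ$. By (D2), there is a finite set of points $c(\gamma)\in[M]$ such that any automorphism fixing them comes from $M^\circ$.

Choose a number field $E'\supset E$ over which $M$, $V$, these points and both elements of $O$ are defined. By (T1), we may assume it contains the Frobenius traces of a faithful representation of $M$. If σ fixes $E'$, then α descends to $M$. There it differs from the action of σ given by the $E'$-structure by conjugation by an element of $M^\circ$. Thus $\varepsilon(\sigma)=1$.

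Now let $\lambda\mid v$ and $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}_\lambda/E_v)$. The $\mathbb Q_\ell$-structure on the completion and the $E_v$-structure $W_v$ give a pair $(\alpha,u)$ over $\overline{\mathbb Q}_\lambda$. By uniqueness over that field, ε restricts to the Galois action on the two families for $W_v$. This is the quadratic character of $(-1)^{\operatorname{rk}W/2}\operatorname{disc}W_v$. ∎

**Proposition 2.** *Let $\mathcal F$ be an irreducible $E$-system of weight one on an open subset of $\mathbb P^1$, with perfect alternating pairings into $E_v(-1)$. Suppose inertia at $0$ acts unipotently, with logarithm $N_v$. Assume that $N_v^2=0$ and that its rank $r$ is positive, even and independent of $v$. Then the discriminants of the forms $\langle N_vx,y\rangle$ on $\mathcal F_v/\ker N_v$ are global.*

*Proof.* Let Σ be the complement of the open set, and choose the coordinate so that $\infty\notin\Sigma$. Let $\mathcal G=j_*\mathcal F$, and let $c\ge r$ be its total conductor.

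*Two families.* Let $B_1$ be the affine space of monic quintic polynomials, and let $B_0$ consist of those divisible by $x^2$. A general $g\in B_1$ is étale over Σ. The same holds in $B_0$, apart from the double zero at $0$. In both cases $g^*\mathcal G$ is a middle extension, because inertia at $0$ is unipotent. Hence
$$\mathcal H_g=H^1(\mathbb P^1,g^*\mathcal G)(1)$$
is a nondegenerate quadratic space.

Pullback embeds $H^1(\mathbb P^1,\mathcal G)(1)$ in $\mathcal H_g$, multiplying the form by $5$. Let $\mathcal H'_g$ be the orthogonal complement. By (T2), these complements give compatible sheaves of weight zero on dense open subsets of $B_1$ and of $B_0$.

Let $t$ be the trace function of $\mathcal G$ divided by $q^{1/2}$. In either family, the values $g(x)$ for $x\in\mathbb F_q^\times$ are uniformly distributed and pairwise independent. By (T3),
$$\operatorname{avg}_g\Big|\sum_{x\in\mathbb P^1(\mathbb F_q)}t(g(x))-\sum_{y\in\mathbb P^1(\mathbb F_q)}t(y)\Big|^2=(1+o(1))q .$$

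A generically nonzero $H^2(\mathbb P^1,g^*\mathcal G)$ would make this average of order $q^2$ for infinitely many $q$. So $H^2$, and dually $H^0$, vanishes generically. The Grothendieck–Ogg–Shafarevich formula then shows that $\mathcal H'$ has rank $4c$ on $B_1$ and $4c-r$ on $B_0$. By the estimate and (T3), it is irreducible in both cases.

Lemma 1 now shows that the generic discriminant of $\mathcal H$ on $B_1$, divided by that on $B_0$, is global. It remains to identify this ratio at a fixed $v$.

*Degeneration.* Choose a general $g_0=x^2h$, and put $g_\epsilon=x(x-\epsilon)h$. Its generic member is étale over Σ, so it lies in the locus where $\mathcal H$ is lisse.

Let Ψ be the nearby cycles of $g_\epsilon^*\mathcal G[1]$ at $\epsilon=0$. Nearby cycles preserve perversity and commute with duality [I, §4]. Thus Ψ is a self-dual perverse sheaf, and $H^0(\mathbb P^1,\Psi)$ is the generic quadratic space $\mathcal H_{g_\epsilon}$. Away from $x=0$, we have $\Psi=g_0^*\mathcal G[1]$.

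Let $A\subset\Psi$ be the largest subobject supported at $0$, and let $b$ be the restriction of the pairing to $A$. The largest quotient supported at $0$ is $A^\vee$, and $b$ is the composite $A\to\Psi\to A^\vee$. So, in the Grothendieck group, Ψ exceeds the intermediate extension by
$$e=2\dim A-\operatorname{rk}b$$
copies of the skyscraper sheaf. Comparing Euler characteristics gives $e=r$.

The data $(A,b,e)$ depend only on $\mathcal G$ and its pairing on the strict henselization at $0$. They are additive in orthogonal sums and vanish for constant sheaves. The form $b$ scales with the pairing.

Diagonalize $\langle N_vx,y\rangle$ as $\langle n_1,\dots,n_r\rangle$. Near $0$, the sheaf $\mathcal G$ is an orthogonal sum of a constant sheaf and $r$ copies of one rank-two unipotent block, with pairings scaled by $n_1,\dots,n_r$. Each block therefore has $e=1$, which forces $\dim A=\operatorname{rk}b=1$ for that block.

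Hence $b=\langle\kappa n_1,\dots,\kappa n_r\rangle$ for some $\kappa\in E_v^\times$. In particular $A$ splits off orthogonally, and its complement is the intermediate extension. We obtain
$$\mathcal H_{g_\epsilon}\simeq\mathcal H_{g_0}\perp\langle\kappa n_1,\dots,\kappa n_r\rangle .$$
Since $r$ is even, the ratio of discriminants is $n_1\cdots n_r$. ∎

## 4. Networks

A *network* in a $k$-variety $Y$ consists of:

- a finite graph with vertex set $I$, in which each edge joins two distinct vertices (multiple edges are allowed);
- for each $i\in I$, a smooth connected affine variety $Z_i$ with a morphism to $Y$;
- for each edge $e$ joining $i$ and $j$, marked points of $Z_i$ and $Z_j$ with the same image in $Y$.

For a pure lisse sheaf $W$ on $Y$, put $M_i=H^0(Z_i,W)$. Let $W_e$ be the stalk at the point attached to $e$, and write $u_i(e)\in W_e$ for the value of $u_i\in M_i$.

If $W$ has a perfect symmetric pairing, its restriction to $M_i$ is nondegenerate, by semisimplicity. For $a\in\mathbb Z^I$, define a form on $\bigoplus_iM_i$ by
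$$Q_a(u)=\sum_i a_i\,(u_i,u_i)-2\sum_{e=\{i,j\}}(u_i(e),u_j(e)).$$

**Proposition 3.** *Let $Y$ be smooth, connected and affine, and let $W$ be as in Lemma 1. Fix a network for which $\sum_i\dim M_i$ is even. There is a dense set $\mathcal A\subset\mathbb Z^I$ with the following property: if $a\in\mathcal A$ and $Q_{a,v}$ is nondegenerate for every $v$, then $(\operatorname{disc}Q_{a,v})_v$ is global.*

*Proof.* Fix one place $v_0$ for the geometric choices.

*Step 1: a nodal curve on a surface.* Add a vertex $Y$, joined to all other vertices. It has no nonzero sections, so $Q_a$ is unchanged.

Lift the marked points of $Z_i$ to distinct points of $Z_i\times\mathbb A^2$. By (T4), they lie on a smooth connected affine curve $C_i$ with the same monodromy at $v_0$. By (T2), $H^0(C_i,W_v)=M_{i,v}$ for all $v$.

Glue the $C_i$ according to the graph. This gives a connected affine nodal curve $C\to Y$, which we embed as a closed subscheme of some $Y\times\mathbb A^N$. A curve with only nodes in a smooth variety of dimension at least three lies on a smooth hypersurface section [KA, Thm. 7]. Iterating, we find a smooth connected affine surface $S\supset C$ mapping to $Y$. The added vertex ensures that $W|_S$ is irreducible.

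*Step 2: the boundary.* Choose a smooth projective compactification $j:S\to\bar S$ in which the closures $\bar C_i$ are smooth and meet one another only in $S$. Let $\bar W$ be the reduction of a lattice in $W_{v_0}$.

The singular support of $j_!\bar W$ is a closed conical subset of $T^*\bar S$ of dimension two. A function whose differential avoids it is locally acyclic for $j_!\bar W$ [B]. We claim that, after blowing up outside $S$, no nonzero conormal vector to any $\bar C_i$ lies in the singular support.

At a boundary point of $\bar C_i$, take coordinates $(u,w)$ with $\bar C_i=\{w=0\}$. A Galois cover trivializing $\bar W$ is étale at the generic point of $C_i$. It is therefore generically defined by a monic polynomial $P(u,w;z)$ over the local ring, with discriminant not divisible by $w$.

Blow up the point on the strict transform of $\bar C_i$ successively $n$ times, so that $w=u^nw'$. For large $n$, the boundary near the new point is $\{u=0\}$. Also
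$$P(u,u^nw';z)\equiv P(u,0;z)\pmod{u^n}.$$
By Newton's lemma, for large $n$ the left side splits over the henselization after adjoining the roots of $P(u,0;z)$. Thus $j_!\bar W$ is étale locally pulled back along $u$. Its singular support at this point lies in the line spanned by $du$, whereas the conormal is $dw'$. This proves the claim.

*Step 3: a divisor to smooth.* Choose $\mathcal L$ such that both $\mathcal L$ and $\mathcal L(-\bar C)$ are very ample. A general $C_\infty\in|\mathcal L(-\bar C)|$ has the following properties:

- it is smooth and connected, and meets $\bar C$ transversally at smooth points of $C$;
- its nonzero conormal vectors avoid the singular support;
- $H^0(C_\infty\cap S,W_v)=0$ for all $v$.

For the second property, the projectivized singular support has dimension at most one, and each of its points imposes two conditions. The third follows from (T4) and (T2).

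Let $f_0\in\Gamma=H^0(\bar S,\mathcal L)$ define $\bar C+C_\infty$. The number of nodes of this divisor on $\bar C_i$ is
$$a_i=\mathcal L\cdot\bar C_i-\bar C_i^2.$$
Let $\mathcal A$ be the set of vectors $(a_i)_{i\in I}$ obtained in this way.

Step 2 supplies exceptional curves $F_i$ with $F_i\cdot\bar C_j=\delta_{ij}$. We may take $\mathcal L=\mathcal O(n)\otimes\mathcal O(\sum c_iF_i)$, with arbitrary integers $c_i$ and with $n$ large and divisible. Hence $\mathcal A$ is dense.

*Step 4: an irreducible family.* For general $f\in\Gamma$, let $\mathcal F_f$ be the $H^1$ of the middle extension of $W$ on the curve $\{f=0\}$. These spaces form a symplectic sheaf of weight one. Let $\mathcal F'$ be the orthogonal complement of its geometrically constant part.

By (T4), a general curve $\{f=0\}\cap S$ has $H^2_c(W)=0$. So the trace function of $\mathcal F$ is $-T(f)+O(1)$, where
$$T(f)=\sum_{y\in S(\mathbb F_q),\ f(y)=0}t_W(y).$$
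The events $f(y)=0$ are pairwise independent, each with probability $1/q$. Hence
$$\operatorname{Var}T=q^{-1}(1-q^{-1})\sum_y|t_W(y)|^2=(1+o(1))q .$$
Removing the constant part does not change the variance, and $t_{\mathcal F'}$ has average $O(1)$. By (T3), $\mathcal F'$ is zero or irreducible.

The map $\mathbb G_m\times\Gamma\to\Gamma$, $(t,f)\mapsto f_0+tf$, is isomorphic to a projection. Apply (T4) to a general line in $\mathbb A^1\times\Gamma$. We find that, for general $f_1,f_2$, the curve
$$t\mapsto f_0+tf_1+t^2f_2$$
has full monodromy on $\mathcal F_{v_0}$.

Let $\mathcal C\to\mathbb A^1$ be the corresponding family of curves. Form $\mathcal F_v$ and $\mathcal F'_v$ for this family, at every $v$. By (T2), the $\mathcal F'_v$ are compatible, and are zero or irreducible. We may also assume that $f_1$ is nonzero at the nodes and at the boundary points of $\mathcal C_0$. Then $\mathcal C$ is regular along $\mathcal C_0$.

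*Step 5: the monodromy at $0$.* At a boundary point of $\mathcal C_0$, the projection $\mathcal C\to\bar S$ is étale and $dt$ is conormal to $\mathcal C_0$. So $j_!W_{v_0}$ has no vanishing cycles there.

For any $v$, the vanishing cycles of $j_!W_v$ have finite support. By perversity they are concentrated in degree one [I, §4]. Their total dimension is a difference of Euler characteristics, so it is independent of $v$. Each node contributes $\operatorname{rk}W$. Therefore there are no vanishing cycles at the boundary for any $v$.

Orient all nodes $e$ of $\mathcal C_0$, and define
$$\partial:\bigoplus_iM_i\to\bigoplus_eW_e,\qquad(\partial u)_e=u_{e^+}(e)-u_{e^-}(e),$$
where $u=0$ on the two added components. Then $(\partial u,\partial u)=Q_a(u)$.

The vanishing-cycle sequence contains
$$H^1_c(\mathcal C_{\bar\eta}\cap S,W)\xrightarrow{\ \nu\ }\bigoplus_eW_e\xrightarrow{\ \partial^\vee\ }H^2_c(\mathcal C_0\cap S,W)=\bigoplus_iM_i^\vee .$$
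Thus $\operatorname{im}\nu=(\operatorname{im}\partial)^\perp$.

The sheaf $W$ is constant on the strict henselization at each node. So the Picard–Lefschetz formula [SGA7, XV, §3] applies. It gives unipotent monodromy with $N^2=0$ and
$$\langle Nx,y\rangle=\pm(\nu x,\nu y).$$
The space $\mathcal F_{\bar\eta}$ is the quotient of this $H^1_c$ by the radical of the cup product, and $N$ vanishes on its constant part.

If $Q_a$ is nondegenerate, it follows that
$$\bigoplus_eW_e\simeq Q_a\perp\big(\mathcal F'/\ker N,\ \pm\langle N\cdot,\cdot\rangle\big).$$
The last summand has even dimension. Its dimension is positive because there are more than $|I|$ nodes. Its discriminant is global by Proposition 2, and that of the left side is global by Lemma 1. ∎

## 5. From square classes to equalities

Let $\theta_1,\dots,\theta_s$ span a number field $E$ over $\mathbb Q$. For a rational function $\beta$ in variables $x=(x_1,\dots,x_m)$, put
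$$R_\beta(a)=a_0-\sum_{j=1}^s\theta_j\Big(\frac1{b_j}+\frac1{b'_j}\Big)-\beta(x),\qquad a=(a_0,b,b',x).$$
Let $N=1+2s+m$.

**Lemma 4.** *For each $v$, let $\beta_v\in E_v(x)$. Suppose that the images $\beta_\lambda\in\overline{\mathbb Q}_\lambda(x)$, for all $v$ and all $\lambda\mid v$, form a finite subset $\mathcal B$ of $\overline{\mathbb Q}(x)$. Suppose that $(R_{\beta_v}(a))_v$ is defined, nonzero and global for all $a$ in a dense set $\mathcal A\subset\mathbb Z^N$. Then $\mathcal B$ has one element.*

*Proof.* We first record a local fact.

(∗) Let $v\mid\ell$, let $\epsilon\in E_v^\times$, and let $J\subset E_v(x)$ be finite and nonempty. Then $\epsilon\prod_{\beta\in J}R_\beta(a)$ is a nonsquare on some nonempty open subset of $\mathbb Z_\ell^N$.

To see this, fix $x$ at which the values $\beta(x)$ are defined and distinct. Every element of $\mathbb Q_\ell$ has the form $1/b+1/b'$ with $b,b'\in\mathbb Z_\ell\setminus\{0\}$. So $c=a_0-\sum\theta_j(1/b_j+1/b_j')$ takes every value in $E_v$. Taking $c$ close to one $\beta(x)$, we can make the valuation of the product odd. This proves (∗).

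Choose a finite Galois extension $E'/E$ over which all members of $\mathcal B$ are defined. Then $\beta_\lambda$ depends only on the place $w$ of $E'$ below λ, and $\beta_{\sigma w}=\sigma\beta_w$.

For $a\in\mathcal A$, let $d_a\in E^\times$ represent the global class. It is a square at every place $w$ at which all the $R_\beta(a)$ are squares. By Chebotarev and Kummer theory, we can choose $J(a)\subset\mathcal B$ with
$$d_a\equiv\prod_{\beta\in J(a)}R_\beta(a)\pmod{E'^{\times2}}.$$

Call β *frequent* if $\beta=\beta_w$ for infinitely many $w$ split over $E$. Some β is frequent. Let β be frequent and let $J\ne\{\beta\}$. Apply (∗) at such a $w$ to the symmetric difference of $J$ and $\{\beta\}$. This gives a nonempty open condition on $a\in\mathbb Z_\ell^N$ that excludes $J(a)=J$. The prime ℓ can be chosen outside any finite set.

If two elements were frequent, we could exclude every subset $J$, using distinct primes. That contradicts the density of $\mathcal A$. So there is a unique frequent element $\beta_*$. It is Galois invariant, hence defined over $E$.

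Now fix any place $v\mid\ell_0$. Impose open conditions at finitely many primes other than $\ell_0$ that force $J(a)=\{\beta_*\}$. Then $\epsilon_a=d_aR_{\beta_*}(a)$ lies in the finite group
$$\ker\big(E^\times/E^{\times2}\to E'^\times/E'^{\times2}\big).$$

Finitely many places $v_i\nmid\ell_0$ distinguish the elements of this group. At $v_i$, the class of $\epsilon_a$ is that of $R_{\beta_{v_i}}(a)R_{\beta_*}(a)$. This class is locally constant off a hypersurface. After shrinking the conditions, still away from $\ell_0$, we may therefore assume that $\epsilon_a=\epsilon$ is constant.

The remaining $a\in\mathcal A$ are dense in $\mathbb Z_{\ell_0}^N$. For all of them, $\epsilon R_{\beta_v}(a)R_{\beta_*}(a)$ is a square in $E_v$. By (∗), $\beta_v=\beta_*$. ∎

We now apply this to systems that need not be self-dual. A *pair* $(Y,V)$ consists of a smooth connected affine $k$-variety and an irreducible compatible system on it with finite-order determinant. Put $n=\operatorname{rk}V$ and $\mathcal V=V\boxtimes V^\vee$, so that $\mathcal V_{(y,z)}=\operatorname{Hom}(V_z,V_y)$.

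Consider a network in $Y\times Y$, with coefficients in $\mathcal V$. An oriented edge $e:i\to j$ defines a map $A_e:M_i\to M_j$: evaluate at the marked point, then project $\pi_1(Z_j)$-equivariantly onto the invariants. The *trace* of a closed walk is the trace of the composite of its edge maps.

The network has *finitely many types* if all these traces lie in $\overline{\mathbb Q}$ and only finitely many functions $\{\text{closed walks}\}\to\overline{\mathbb Q}$ occur as λ varies.

A *loop* is a network whose graph is a cycle on vertices $0,\dots,m$, with $m\geq2$, and in which $Z_0$ is the diagonal. Its *holonomy* $\xi_\lambda$ is the trace of the walk going once around in a chosen direction.

**Proposition 5.** *If a loop has finitely many types, its holonomy is independent of λ.*

*Proof.* *Step 1: reduction.* Loops of the same length can be multiplied, by taking products of varieties and exterior products of sheaves. Traces of walks multiply. Every pair has a *trivial loop*, with all vertices diagonal and all marked points equal. Its traces are all $1$.

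Take a Kummer system on $\mathbb G_m$ of order $d\ge3$ prime to $p$. In its trivial loop at $(1,1)$, replace $Z_1$ by the map $z\mapsto(z^d,1)$, marked at $1$ and at a primitive $d$-th root of unity. A walk of winding number $w$ now has trace $\zeta^w$, where ζ has order $d$ and is independent of λ.

Let $\xi'_\lambda$ denote the holonomy in the reverse direction. The two numbers $\xi+\xi'$ and $\zeta\xi+\zeta^{-1}\xi'$ determine ξ. After multiplying by the two Kummer loops just described, it therefore suffices to prove:

> If $V$ is not geometrically self-dual, then $\xi_\lambda+\xi'_\lambda$ is independent of λ.

*Step 2: parameters.* Let $L$ be the number field generated by the Frobenius traces of $\mathcal V$. By purity, complex conjugation acts on $L$ and takes these traces to those of $\mathcal V^\vee$. Since $\mathcal V\not\simeq\mathcal V^\vee$, its fixed field $E$ has index two. Write $L=E(\sqrt\delta)$.

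The field $L$ is spanned over $\mathbb Q$ by products of at most $h$ traces, for some $h\geq1$. Replace $(Y,V)$ by its $h$-th power, multiplying the loop by trivial loops.

Let Φ be any product of powers of the Frobenius endomorphisms of the factors, with zeroth powers allowed. Let $\varphi:V\to\Phi^*V$ be the canonical isomorphism. At a fixed point $y$, put $t_y=\operatorname{tr}\varphi_y$, so that $\bar t_y=\operatorname{tr}\varphi_y^{-1}$. As Φ and its fixed points $y,z$ vary, the numbers $t_y\bar t_z$ lie in $L$ and span it.

On the graph $u\mapsto(\Phi u,u)$, the sections of $\mathcal V$ form the line spanned by φ. The projection onto this line is $\alpha\mapsto n^{-1}\operatorname{tr}(\varphi^{-1}\alpha)\varphi$. An edge joining the graph to the diagonal at a fixed point $y$ therefore has edge maps
$$\varphi\mapsto (t_y/n)\cdot1,\qquad 1\mapsto(\bar t_y/n)\varphi.\tag{1}$$

Join such a graph to vertex $0$ by two edges, at $y$ and $z$. The four walks out to this vertex and back have total trace
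$$\theta=(t_y+t_z)(\bar t_y+\bar t_z)/n^2 .$$
Allowing $y=z$, these numbers span $E$. Choose a spanning family $\theta_1,\dots,\theta_s$, and attach two such vertices for each $\theta_j$. The enlarged network still has finitely many types.

*Step 3: an orthogonal system.* Let $T=\{z\in\mathbb A^1:2z\ne1\}$. The involution $(y,y',z)\mapsto(y',y,1-z)$ acts freely on $Y\times Y\times T$. Let π be the quotient map, and put $W=\pi_*\mathcal V$.

Then $\pi^*W=\mathcal V\oplus\mathcal V^\vee$, and the hyperbolic form descends to $W$. The system $W$ is irreducible of even rank, with traces in $E$.

Move every vertex other than $0$ to the quotient, using one fixed point of $T$. For vertex $0$, use the quotient of $\Delta_Y\times T$. For $i\ne0$, the sections of $W$ are $M_i\oplus M_i^\vee$. At vertex $0$, they form the line spanned by $(1,1)$.

For $\lambda\mid v$, the sheaf $W_\lambda$ descends to $E_v$. Indeed, if its Schur index is $d_0$, then $W_\lambda^{\oplus d_0}$ has an $E_v$-model whose endomorphisms form a division algebra of dimension $d_0^2$. This algebra acts on the sections at vertex $0$, a space of dimension $d_0$. Hence $d_0=1$. The line of invariant forms descends too.

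Finally, add an isolated copy of vertex $0$, so that the total dimension of the spaces of sections is even. Proposition 3 now applies.

*Step 4: its discriminant.* Denote the parameters by $a_0$ at vertex $0$, by $a_0'$ at its copy, by $x_1,\dots,x_m$ on the rest of the cycle, and by $b_j,b'_j$ at the attached vertices. Relative to the pairings on the spaces of sections, $Q_a$ is given by the operator $\operatorname{diag}(a)-\sum_eA_e$, summed over oriented edges.

Let $Q_a^*$ be its block away from vertex $0$ and its copy. Let $\mathsf J$ act as $\sqrt\delta$ on $\mathcal V$ and as $-\sqrt\delta$ on $\mathcal V^\vee$. It is defined over $E_v$, because a Galois automorphism exchanges the two summands exactly when it moves $\sqrt\delta$.

The operator $\mathsf J$ is skew-adjoint for $Q_a^*$. An alternating matrix has square determinant. So, when $Q_a^*$ is nondegenerate, its discriminant is $\det\mathsf J$, a fixed power of $-\delta$.

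Next compute the Schur complement at vertex $0$, by expanding the inverse of the other block as a geometric series. This gives a sum over walks from $0$ to $0$ with no intermediate return. For $W$, each walk contributes the mean of its traces for $\mathcal V$ and $\mathcal V^\vee$. By transposition, the latter is the trace of the reversed walk for $\mathcal V$. Hence the Schur complement is $R_{\beta_v}(a)$, where $\beta_v\in E_v(x)$ has image
$$\beta_\lambda(x)=\sum_{0\to i_1\to\cdots\to i_l\to0}\frac{\text{trace of the walk for }\mathcal V_\lambda}{x_{i_1}\cdots x_{i_l}},\qquad i_1,\dots,i_l\in\{1,\dots,m\}.$$

Traces of closed walks determine $\beta_\lambda$ and the determinants of the operators above. So these functions are defined over $\overline{\mathbb Q}$, and only finitely many occur. Remove their zeros, and those of the $R_{\beta_\lambda}$, from the set $\mathcal A$ of Proposition 3, ignoring any $\beta_\lambda$ that is identically zero. For the remaining $a$,
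$$\operatorname{disc}Q_{a,v}=a_0'\cdot\det\mathsf J\cdot R_{\beta_v}(a).$$
Here the norm of $(1,1)$ occurs twice and cancels modulo squares.

Thus $(R_{\beta_v}(a))_v$ is global on a dense set. By Lemma 4, $\beta_\lambda$ is independent of λ. Its coefficient of $(x_1\cdots x_m)^{-1}$ is $\xi_\lambda+\xi_\lambda'$. ∎

## 6. Proof of Theorem A

### 6.1. Reductions

The $D$-component of $\hat f_\lambda$ is the canonical projection, because characters of $D$ come from $\operatorname{Spec}\mathbb F_p$. So we need only consider the $\hat\Pi$-component.

For an open immersion, these components are surjective and induce the same map on GIT quotients. They therefore have the same kernel, and are conjugate by (D2). The construction of $\hat f_\lambda$ respects composition, and surjections can be cancelled. We may thus assume that $X$ and $X'$ are affine.

By (D1) and (D3), it suffices to treat the maps
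$$\phi_\lambda:\hat\Pi'^{\rm mot}\to G_2,$$
where $G_2$ is a finite-type quotient of $\hat\Pi$ with $G_2^\circ$ simply connected. Their composites with a faithful representation are isomorphic, by Frobenius traces. In particular they have the same kernel.

Choose a finite-type quotient $G_1$ of $\hat\Pi'$, with $G_1^\circ$ simply connected, such that $\phi_\lambda|_{\hat\Pi'^\circ}$ factors through $G_1^\circ$. Let $\mathrm{pr}$ be the projection to $G_1$. Dividing by the common kernel gives embeddings
$$\psi_\lambda=(\mathrm{pr},\phi_\lambda):H\hookrightarrow G\subset G_1\times G_2.$$
Here $G$ is the union of the components meeting the image, which does not depend on λ. Let $H_1\subset H$ be the image of $\hat\Pi'^\circ$. Then $\mathrm{pr}:H_1\to G_1^\circ$ is an isomorphism.

Let $\rho_\lambda:\Pi'\to G(\overline{\mathbb Q}_\lambda)$ and $\rho'_\lambda:\Pi'\to H(\overline{\mathbb Q}_\lambda)$ be the natural maps. Normalize $\deg:\Pi'\to\hat{\mathbb Z}$ so that, for γ of degree $r\in\mathbb Z_{\ge0}$, the endomorphism $\mathrm{Fr}^r\circ\gamma$ of the universal cover is $k$-linear. Here Fr is absolute Frobenius. We need three facts.

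**(a)** *The $\psi_\lambda$ lie in finitely many $G^\circ$-conjugacy classes.*

This is the usual Weil–Richardson argument. Homomorphisms whose composite with a faithful representation has a given isomorphism class form a variety. Its $G^\circ$-orbits are open, since $H^1(H,\operatorname{Lie}G)=0$.

**(b)** *For γ of integer degree, the coset $C_\gamma=\rho'_\lambda(\gamma)H_1$ is defined over $\overline{\mathbb Q}$ and independent of λ.*

Indeed, $\hat\Pi'^{\rm mot}/\hat\Pi'^\circ=\Pi'\times_{\hat{\mathbb Z}}D$. The $D$-component of γ raises each Weil number to a fixed integer power.

**(c)** *After conjugating $\Pi\to G_2(\overline{\mathbb Q}_\lambda)$ by $G_2^\circ$, there is a unipotent $u_\lambda$ centralizing $\psi_\lambda(H)$ such that, for γ of integer degree,*
$$\rho_\lambda(\gamma)=\psi_\lambda(\rho'_\lambda(\gamma))\,u_\lambda^{\deg\gamma}.$$

To see this, let $A$ be the Zariski closure of the image of $\Pi'$ in $G_2$. The closure $A_0$ of the geometric subgroup is reductive by (T2), and $A/A_0$ is commutative. For the unipotent radical $U$ of $A$, we get $[A,U]\subset A_0\cap U=1$. So $A=A^{\rm red}\times U$. The first projection defines $\phi_\lambda$, and the second factors through the degree.

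### 6.2. Mixed moments

Let $Y_0$ be the product over $k$ of the connected geometric covers of $X'$ and $X$ defined by $\pi_0(G_1)$ and $\pi_0(G_2)$. Let $Z_H$ be the geometric cover of $X'$ defined by the finite image of its geometric fundamental group in $H/H_1$. These covers do not depend on λ, and there is a natural map $Z_H\to Y_0$.

Their monodromy groups in $G$ are $G^\circ$ and $\psi_\lambda(H_1)$, respectively. Indeed, arithmetic monodromy modulo geometric monodromy is commutative, while $G^\circ$ and $H_1$ are connected and semisimple.

For $\gamma\in\Pi'$ of degree $r\in\mathbb Z_{\ge0}$, the map $\Phi_\gamma=\mathrm{Fr}^r\circ\gamma$ acts on $Y_0$, on $Z_H$, and on the product $\tilde Y_0=\tilde X'\times_k\tilde X$ of universal covers. We have $\Phi_{\gamma\gamma'}=\Phi_\gamma\Phi_{\gamma'}$. If $r>0$, then $\Phi_\gamma$ is the Frobenius endomorphism of an $\mathbb F_{p^r}$-model of $Y_0$.

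Let $V$ be a representation of the subgroup generated by $G^\circ$ and the component of γ, and assume it is irreducible on $G^\circ$. By (D1), it defines a pair $(Y_0,V)$ on this model. On $\tilde Y_0$ the sheaf is constant, and its Frobenius structure $\varphi:V\to\Phi_\gamma^*V$ is $\rho_\lambda(\gamma)$. For $\gamma=1$, use a model with connected monodromy and take $\varphi=1$.

By Peter–Weyl, the characters of such representations span the regular functions on the corresponding component of $[G]$. Fix, for each component, finitely many of them generating its algebra of functions.

By (T3), there is $r_0\ge1$ with the following property. If $\deg\gamma\ge r_0$, then each chosen $V$ for the component of γ has nonzero trace at some fixed point of $\Phi_\gamma$. This is also true for $\gamma=1$. Put
$$\mathcal M=\{1\}\cup\{\gamma\in\Pi':\deg\gamma\in\mathbb Z_{\ge r_0}\}.$$
This monoid is dense in $\Pi'$.

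Choose $\gamma_1,\dots,\gamma_m\in\mathcal M$. For each $i$, choose either $K_i=G^\circ$ or $K_i=\psi_\lambda(H_1)$, making the same choice for all λ. Let a variable $x_i$ range over the $K_i$-coset $K_i\psi_\lambda(C_{\gamma_i})$. For subsets $S_1,\dots,S_s\subset\{1,\dots,m\}$, form the words
$$w_j=\prod_{i\in S_j}x_i,$$
with factors in increasing order. Regular functions can be averaged over each coset, using the Reynolds operator of $K_i$.

**Proposition 6.** *For every regular function $F$ on $[G]^s$, the average of $F([w_1],\dots,[w_s])$ over all the variables is independent of λ.*

*Proof.* By linearity, and by repeating words, we may assume that $F=\prod_j\operatorname{tr}(w_j\mid V_j)$, with each $V_j$ among the chosen representations. Put $Y=Y_0^s$, $V=\boxtimes_jV_j$ and $n=\dim V$.

For $x\in G$, let $x^{(i)}\in G^s$ have entry $x$ in the coordinates $j$ with $i\in S_j$, and entry $1$ elsewhere. Given representatives $g_i$ of the cosets, put
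$$d_i=g_1^{(1)}\cdots g_{i-1}^{(i-1)},\qquad g=d_{m+1}.$$
Let $P_i$ be the equivariant projector of $V$ onto the invariants of $d_iK_i^{(i)}d_i^{-1}$. The required average is
$$\operatorname{tr}(P_1\cdots P_m\,g).\tag{2}$$

*Construction of a loop.* Choose a point of $\tilde X'$. It gives base points in $Z_H$ and $Y_0$, both denoted by $o$. Put
$$\delta_{ij}=\prod_{i'\in S_j,\ i'<i}\gamma_{i'},\qquad y_i=(\Phi_{\delta_{ij}}o)_j\in Y,\qquad\Phi=\prod_j\Phi_{\delta_{m+1,j}}.$$
Thus $y_{m+1}=\Phi y_1$.

For $1\le i\le m$, let $Z_i$ be $Y_0$ or $Z_H$, according to the choice of $K_i$. Map it to the $j$-th factor of $Y$ by $\Phi_{\delta_{ij}}$ if $i\in S_j$, and to the constant $\Phi_{\delta_{ij}}o$ otherwise. Its marked points $o$ and $\Phi_{\gamma_i}o$ map to $y_i$ and $y_{i+1}$.

Place this chain in $Y\times\{y_1\}$. It begins on the diagonal $Z_0$ and ends on the graph $Z_{m+1}=\{(\Phi u,u)\}$. Close the loop at a fixed point $z$ of Φ with $t_z\ne0$. Such a point exists by the choice of $\mathcal M$, and $t_z$ is algebraic and independent of λ.

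All incidences except the closing edge already hold on the covers built from $\tilde Y_0$. There the stalks of $\mathcal V$ are $\operatorname{End}V$. Using $g_i=\rho_\lambda(\gamma_i)$ in the definitions of $P_i$ and $g$, the spaces of sections are
$$M_0=\langle1\rangle,\qquad M_i=P_i\operatorname{End}V,\qquad M_{m+1}=\langle g\rangle .$$
The respective projections send α to
$$n^{-1}\operatorname{tr}(\alpha)\cdot1,\qquad P_i\alpha,\qquad n^{-1}\operatorname{tr}(g^{-1}\alpha)\,g.$$
The closing edge is given by (1), at the point $z$.

*The loop has finitely many types.* We make two changes to the $g_i$, neither of which alters the trace of any closed walk.

First, use (c) and regard $u_\lambda$ as a variable in the centralizer of $\psi_\lambda(H)$ in $G^\circ$. Every trace is a regular class function of this variable. The centralizer is reductive, so we may replace the unipotent element $u_\lambda$ by $1$.

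Second, replace $g_i$ by $cg_i$ with $c\in K_i$. This multiplies $g$ and all later $d_{i'}$ on the left by $\kappa=d_ic^{(i)}d_i^{-1}$. We have $\kappa P_i=P_i\kappa=P_i$. So the identity on $M_0,\dots,M_i$, together with left multiplication by κ on the later spaces, intertwines all edge maps.

By (b), we may therefore take $g_i=\psi_\lambda(h_i)$ for fixed $h_i\in C_{\gamma_i}(\overline{\mathbb Q})$. The traces are then algebraic and depend only on the $G^\circ$-conjugacy class of $\psi_\lambda$. By (a), the loop has finitely many types.

Its holonomy in the direction $0\to m+1\to m\to\cdots\to1\to0$ is $n^{-2}\bar t_z$ times (2). Proposition 5 completes the proof. ∎

### 6.3. Reconstruction

Fix places $\lambda,\lambda'$ and an embedding $\overline{\mathbb Q}\subset\mathbb C$. Choose maximal compact subgroups $K\subset G(\mathbb C)$ and $K_H\subset H(\mathbb C)$. Let $\psi,\psi'$ be $G^\circ(\mathbb C)$-conjugates of $\psi_\lambda,\psi_{\lambda'}$ that map $K_H$ into $K$.

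For $\gamma\in\mathcal M$, the set $C_\gamma^c=C_\gamma\cap K_H$ is nonempty. Indeed, the identity component of $H/H_1$ is a central torus, so the image of $K_H$ is its unique maximal compact subgroup. A power of γ has the same image in $H/H_1$ as an integer power of a Frobenius element. By (T1), Frobenius eigenvalues in a faithful representation of $G$ have absolute value one, hence so do those in every representation of $H$. So the image of γ lies in that compact subgroup.

Thus $C_\gamma^c$ is a coset of $K_H\cap H_1$. The union of these cosets is Zariski dense in $H$.

The averages in Proposition 6 are now Haar integrals over components of $K$ and over the sets $\psi(C_\gamma^c)$, or $\psi'(C_\gamma^c)$. Every component of $K$ can occur. Regular functions on $[G]$, restricted to the image of $K$, are closed under complex conjugation. By Stone–Weierstrass, the joint distribution of $([w_1],\dots,[w_s])$ is the same for ψ and $\psi'$.

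In particular the supports agree. So any tuple of classes attained by the words for ψ is also attained for $\psi'$. By compactness, this remains true for infinitely many ordered variables and infinitely many words.

Use three ordered blocks of variables indexed by $K$, followed by variables indexed by the pairs $(\gamma,h)$ with $h\in C_\gamma^c$. For ψ, give each variable its tautological value, $a\in K$ or $\psi(h)$. We obtain maps $\tau_1,\tau_2,\tau_3:K\to K$ and $\eta_\gamma:C_\gamma^c\to C_\gamma^c$ such that
$$[\tau_i(a)]=[a],\qquad[\tau_i(a)\tau_j(b)]=[ab]\quad(i<j),$$
$$[\tau_1(a)\tau_2(b)\tau_3(c)]=[abc],\qquad[\tau_1(a)\psi'(\eta_\gamma h)]=[a\psi(h)].$$

An element of $K$ with class $[1]$ equals $1$. Taking $b=a^{-1}$ in the second relation gives $\tau_1=\tau_2=\tau_3=:\tau$ and $\tau(a^{-1})=\tau(a)^{-1}$. Taking $c=(ab)^{-1}$ in the third shows that τ is a homomorphism.

By the first relation, τ preserves eigenvalues in a faithful unitary representation. Hence it is injective and continuous, and so it is an automorphism of the compact Lie group $K$. Its complexification acts trivially on $[G]$. By (D2), it is conjugation by an element of $G^\circ(\mathbb C)$.

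Taking $a=\psi(h)^{-1}$ in the last relation gives $\psi'(\eta_\gamma h)=\tau(\psi(h))$. Returning to the original embeddings, we find one element $(c_1,c_2)\in G_1^\circ(\mathbb C)\times G_2^\circ(\mathbb C)$ such that, for all γ and $h\in C_\gamma^c$,
$$\mathrm{pr}(\eta_\gamma h)=c_1\,\mathrm{pr}(h)\,c_1^{-1},\qquad\phi_{\lambda'}(\eta_\gamma h)=c_2\,\phi_\lambda(h)\,c_2^{-1}.$$

Write $c_1=\mathrm{pr}(h_1)$ with $h_1\in H_1(\mathbb C)$. The map $\mathrm{pr}$ is injective on each coset of $H_1$, so $\eta_\gamma h=h_1hh_1^{-1}$. Therefore $\phi_{\lambda'}$ is the conjugate of $\phi_\lambda$ by
$$\phi_{\lambda'}(h_1)^{-1}c_2\in G_2^\circ(\mathbb C).$$
This holds on a Zariski-dense subset of $H$, hence everywhere. By (D3), the two maps are $G_2^\circ$-conjugate over $\overline{\mathbb Q}$. This proves Theorem A. ∎
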